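\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cac}{\mathcal C}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cg}{\mathcal G}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}
\newcommand{\co}{\mathcal O}
\newcommand{\car}{\mathcal R}
\newcommand{\cs}{\mathcal S}
\newcommand{\ct}{\mathcal T}
\newcommand{\fd}{\mathfrak D}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\ze}{\zeta}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cov}{\operatorname{Cov}}
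\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sump}{\sideset{}{'}\sum}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Variance blow-up as friction]{Variance blow-up as friction: the quadratic stochastic wave equation in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} In space dimension four, the second Picard iterate of the quadratic wave equation with space-time white noise diverges under every Wick-type renormalization. We determine what happens to the solutions themselves, for the damped equation on the torus in a confined Gibbs state, with frequency cutoff $N$. The coupling and the noise strength are kept fixed. For all local counterterms in a wide range, the solution freezes on times $o(\log N)$, so that no wave dynamics survives. With suitable counterterms, and after time is sped up by $\log N$, it converges in law. The limit is a singular \emph{parabolic} equation of order three, which is a stochastic quantization of the confined $\Phi^3_4$ measure with mobility $1+\sqrt{1-\Delta}$.

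\section{Introduction}

This paper concerns the equation
\begin{equation}\label{model}
\partial_t^2u+\partial_tu+(1-\Delta)u=\la u^2+\sqrt2\,\xi,\qquad t\ge0,\ x\in\T^d,
\end{equation}
where $\xi$ is a space-time white noise and $\la\neq0$. It is known as the hyperbolic $\Phi^3_d$ model. We consider $d=4$, the first dimension in which its perturbative expansion breaks down, and we show that it nevertheless has a nonlinear continuum limit.

The result is best understood by comparison with the Langevin equation
$$\ddot x+\Gamma\dot x=-\nabla H(x)+\sqrt{2\Gamma}\,\dot B .$$
As the friction $\Gamma$ grows, the particle stops moving on bounded time intervals, while $x(\Gamma t)$ converges to a solution of $\dot x=-\nabla H(x)+\sqrt2\,\dot B$. This is the Smoluchowski--Kramers limit (see \cite{CF} for wave equations). There the large parameter is put in by hand. In \eqref{model} the friction equals $1$, but we shall see that the modes below an ultraviolet cutoff $N$ generate a friction of order $\log N$.

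\smallskip

Let us recall what is known. The renormalized quadratic equation was solved locally by Gubinelli, Koch and Oh for $d=2$ \cite{GKO1} and $d=3$ \cite{GKO2}. Oh, Okamoto and Tolomeo \cite{OOT} constructed the equilibrium dynamics of \eqref{model} for $d=3$ and small $\la$, with a taming term that makes the Gibbs measure finite. In higher dimensions one meets an obstruction, now called \emph{variance blow-up}. The following is the white noise case of a theorem of Deya; see Oh and Okamoto \cite{OO} for the periodic setting.

\begin{proposition}[\cite{De}]\label{prop:deya}
Let $d\geq4$. Let $G^n$ and $\xi^n$ be the frequency-truncated wave kernel and the mollified white noise on $\R_+\times\R^d$, and set $\Psi^n:=G^n*\xi^n$. There is a test function $\Phi$ such that, for all deterministic functions $c_n$,
$$\E\Big[\big|\big\langle G^n*\big((\Psi^n)^2-c_n\big),\Phi\big\rangle\big|^2\Big]\longrightarrow\infty .$$
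\end{proposition}

One way past such a threshold is to multiply the noise by a vanishing constant. This was done for the KPZ equation by Hairer \cite{Ha} and by Gerencs\'er and Toninelli \cite{GT}. Li, Li, Liu, Oh and Tzvetkov \cite{LLLOT} recently carried it out for the quadratic wave equation on $\T^2$ with rough Gaussian data, and Oh and Tzvetkov \cite[Remark 2.6]{OT} raise the question of higher dimensions. For the white noise equation, these works leave three questions open.

\smallskip
\noindent$(\mathfrak a)$ Proposition \ref{prop:deya} is about one term of an expansion. \emph{Do the solutions themselves fail to have a wave-type limit, even if a mass counterterm is allowed?}

\smallskip
\noindent$(\mathfrak b)$ The limits just cited require a vanishing amplitude. \emph{Is there a nontrivial limit at fixed coupling and fixed noise strength?}

\smallskip
\noindent$(\mathfrak c)$ \emph{If so, which equation does it solve, and what becomes of the infinite variance?}

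\smallskip

Here is the mechanism behind our answers. Two modes $p$ and $k-p$ with $|p|\gg|k|$ exert a force on the mode $k$. Part of this force oscillates only at the slow frequency $k\cdot p/|p|$, and decorrelates at rate $1$. The variance of this part is $\la^2\sum_{|p|\le N}|p|^{-4}$, which is the divergence in Proposition \ref{prop:deya}. In equilibrium, a fluctuating force comes with a friction equal to the time integral of its correlation function, here
\begin{equation}\label{heur}
\la^2\sum_{1\le|p|\le N}\frac{|p|^{-4}}{1+(k\cdot p/|p|)^2}\ \sim\ \frac{4\pi^2\la^2\log N}{1+\sqrt{1+|k|^2}} .
\end{equation}
A similar slowing down of soft modes by hard ones was predicted for hot gauge fields by Arnold, Son and Yaffe \cite{ASY}; see also B\"odeker \cite{Bo}. We prove that \eqref{heur} governs the nonlinear equation.

\section{Main result}

\subsection{Setting and notations}
We equip $\T^4=(\R/2\pi\mathbb Z)^4$ with its normalized measure. The product and norm of $L^2(\T^4)$ are $\langle\cdot,\cdot\rangle$ and $|\cdot|$; for tensors, $|\cdot|$ is the Hilbert--Schmidt norm. Fourier coefficients are written $\phi_p$. We use the multipliers
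$$\om:=\sqrt{1-\Delta},\qquad \mu:=1+\om,$$
with symbols $\om_p$ and $\mu_p$. The scales $J,K,L,M,N,\La$ are powers of $2$, rounded down when necessary. We set $\ell_M:=1+\log_2M$ and $\ell:=\ell_N$. Let $P_M$ be the projection on $\{|p|_\infty\le M\}$, let $\ct_M$ be the space of real functions in its range, and put $\Delta_1:=P_1$, $\Delta_M:=P_M-P_{M/2}$. The symbols $\nabla$, $\dv$ and $D^n$ refer to the Euclidean space $\ct_N$.

A cubic potential is unbounded below, so an equilibrium state requires a confinement. We take one that vanishes on a large set. Fix a smooth even convex function $U$ on $(-2,2)$ which vanishes exactly on $[-1,1]$ and equals $(2-|y|)^{-8}$ near $\pm2$.

\begin{definition}
Given $R\geq1$, set
$$W_M(\phi):=\int_{\T^4}U\Big(\frac{\Delta_M\phi}{RM\ell_M}\Big),\qquad W:=\sum_MW_M,$$
and $\co_N:=\{\phi\in\ct_N:\|\Delta_M\phi\|_\infty<2RM\ell_M\text{ for all }M\}$. Given counterterms $m_N,c_N\in\R$, set
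$$V_N(\phi):=\int_{\T^4}\Big(-\frac\la3\phi^3+\frac{m_N}2\phi^2+c_N\phi\Big),\qquad H_N(\phi):=\frac12|\om\phi|^2+W(\phi)+V_N(\phi).$$
The Gibbs measure $\nu_N$ is the probability measure on $\co_N$ with density proportional to $e^{-H_N}$.
\end{definition}

If $\|\Delta_M\phi\|_\infty=(2-\delta)RM\ell_M$, then by Bernstein's inequality the argument of $U$ has modulus at least $2-2\delta$ on a ball of radius $\gtrsim\delta/M$. Hence $1+W_M\gtrsim(\delta M)^{-4}$. It follows that $W$ tends to infinity at $\partial\co_N$, and that
\begin{equation}\label{wall}
|D^nW_M|\lesssim_n\big(M(1+W_M)\big)^{C_n}\1_{\{W_M>0\}}.
\end{equation}

Our approximation of \eqref{model} is the Langevin equation of $H_N$,
\begin{equation}\label{eq}
\partial_t^2u_N+\partial_tu_N+(1-\Delta)u_N=\la P_N(u_N^2)-m_Nu_N-c_N-\nabla W(u_N)+\sqrt2\,P_N\xi .
\end{equation}
The energy is a Lyapunov function, so solutions are global. The product of $\nu_N$ with the standard Gaussian measure on $\ct_N$ is invariant for $(u_N,\partial_tu_N)$. \emph{From now on $u_N$ is the stationary solution with this law.} Its law is invariant under time reversal.

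\subsection{Main result}

\begin{theorem}\label{main}
Fix $\la\ne0$, $R\geq1$, $\varepsilon>0$, and set $\tau_N:=4\pi^2\la^2\log N$. There is an absolute constant $\eta>0$ such that the following holds as $N\to\infty$.

\smallskip
\noindent$(i)$ \emph{(Freezing.)} Let $c_N$ be arbitrary and $|m_N|\lesssim N^\eta$. Then the processes $u_N(\tau_N\,\cdot)$ are tight in $C(\R_+;H^{-1-\varepsilon}(\T^4))$. In particular, whenever $T_N=o(\log N)$,
$$\sup_{t\le T_N}\|u_N(t)-u_N(0)\|_{H^{-1-\varepsilon}}\longrightarrow0\quad\text{in probability}.$$

\smallskip
\noindent$(ii)$ \emph{(Parabolic limit.)} Let $m_N:=2\la^2\sum_{|p|_\infty\le N}\om_p^{-4}$. There are constants $c_N$ for which $\nu_N$ converges weakly to a probability measure $\nu$ on $H^{-1-\varepsilon}(\T^4)$. The form
$$\ce(F,F):=\int\langle\nabla F,\mu\nabla F\rangle\,d\nu,$$
defined on smooth functions of finitely many modes, is closable in $L^2(\nu)$. The processes $u_N(\tau_N\,\cdot)$ converge in law in $C(\R_+;H^{-1-\varepsilon}(\T^4))$ to the stationary diffusion $u$ associated with its closure. This diffusion solves
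\begin{equation}\label{limit}
\partial_tu=\mu\Big[(\Delta-1)u-\nabla W(u)+\lim_{L\to\infty}\big(\la(P_Lu)^2-m_Lu-\tilde c_L\big)\Big]+\sqrt{2\mu}\,\tilde\xi
\end{equation}
for a space-time white noise $\tilde\xi$ and constants $\tilde c_L$. Here the equation is integrated in time and tested against trigonometric polynomials, and the limit is taken in $L^2(\mathbb P)$.

\smallskip
\noindent$(iii)$ \emph{(The confinement is inactive at small coupling.)} With the counterterms of $(ii)$, for every $T>0$,
$$\lim_{R\to\infty}\ \liminf_{\la\to0}\ \liminf_{N\to\infty}\ \mathbb P\big(\nabla W(u_N(t))=0\text{ for all }t\le T\tau_N\big)=1 .$$
\end{theorem}

In this equilibrium setting, the theorem answers the three questions above.

\smallskip
\noindent$(\mathfrak a)$ On the original time scale, every limit point is constant in time.

\noindent$(\mathfrak b)$ Two local counterterms and a renormalization of time give a limit for every fixed $\la\neq0$.

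\noindent$(\mathfrak c)$ The infinite variance becomes the noise and the friction in \eqref{limit}. The inertial term disappears, and wave propagation survives only in the nonlocal mobility $\mu$.

\begin{remark}
By $(iii)$, for $R$ large and $\la$ small but independent of $N$, the process $u_N$ solves the \emph{unconfined} equation up to time $T\tau_N$ with probability close to $1$. Our setting does differ from that of \cite{De}: we work on the torus, with damping, a Galerkin cutoff and Gibbs initial data. We make no claim about the undamped equation started from zero, or about $d\geq5$.
\end{remark}

\begin{remark}
We never expand the solution in Picard iterates. The proof uses perturbed test functions \cite{PSV}, a normal form \cite{Sh}, and the forward-backward martingales of Lyons and Zheng \cite{LZ}. The treatment of intermediate scales is inspired by the two-scale method of \cite{GOVW}. The lattice count and the cancellation in Section \ref{sec:cubic} are analogues of the basic counting lemma of \cite{Br} and of the sine cancellation of \cite{GKO2,BDNY}.
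\end{remark}

Section \ref{sec:static} compares the high modes with a Gaussian field. Section \ref{sec:slow} constructs a slow variable close to each low mode and proves $(i)$. Section \ref{sec:measure} constructs $\nu$. Parts $(ii)$ and $(iii)$ are proved in Sections \ref{sec:limit} and \ref{sec:wall}. The appendix contains two facts about finite-dimensional resolvents.

\subsection{Generator and effective potentials}
We write $(\phi,\ze)$ for the position and the velocity. The expectation under the invariant measure is $\E$, the corresponding $L^2$ norm is $\|\cdot\|$, and $\E_L$ is the conditional expectation given $P_L\phi$. The generator of \eqref{eq} is $\cl=\ca+\cs$, where
$$\ca:=\langle\ze,\nabla_\phi\rangle-\langle\nabla H_N,\nabla_\ze\rangle,\qquad\cs:=\dv_\ze\nabla_\ze-\langle\ze,\nabla_\ze\rangle .$$

The set $\co_N$ is a product over dyadic blocks. So for $L\le N$ the law of $P_L\phi$ has density proportional to $e^{-H_{N,L}}$ on $\co_L$, where
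$$H_{N,L}(\phi)=\tfrac12|\om\phi|^2+W(\phi)+V_{N,L}(\phi),\qquad V_{N,L}(0)=0,$$
and $V_{N,L}$ is smooth up to the boundary. For $v,v'\in\ct_L$ and $F$ polynomial, differentiation under the integral gives
\begin{gather}
\nabla H_{N,L}=\E_L[P_L\nabla H_N],\qquad\partial_v\E_LF=\E_L\partial_vF-\Cov_L(F,\partial_vV_N),\label{diff}\\
D^2V_{N,L}[v,v']=\E_LD^2V_N[v,v']-\Cov_L(\partial_vV_N,\partial_{v'}V_N).\label{hessform}
\end{gather}
By \eqref{wall}, the densities vanish to infinite order at the boundary, so integrations by parts produce no boundary terms. Implicit constants may depend on $\la$ and $R$, but exponents denoted by $C$ are absolute. The cutoff $N$ is assumed large.

\section{The Gibbs measure at high frequencies}\label{sec:static}

For later use, in this section we replace $V_N$ by
\begin{equation}\label{general}
V(\phi):=-\frac\la3\int\big(\theta\phi^3+(1-\theta)(P_{N/2}\phi)^3\big)+\int\Big(\frac m2\phi^2+c\phi\Big),\qquad\theta\in[0,1],
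\end{equation}
and we write $\ff:=-\nabla V$. We call $L$ \emph{admissible} if $\ell^5+|m|\le L\le N$. Fix such an $L$. All estimates in this section are uniform in $\theta,m,c,L,N$, and in $\la$ in a bounded set. Put
$$\E^\circ:=\E[\,\cdot\,|\,P_L\phi=0],\qquad\|F\|_*:=\sup_{\co_L}\big(\E_L|F|^\varrho\big)^{1/\varrho},\qquad\fd:=(\om^{-1}\nabla_\phi,\nabla_\ze).$$
Bounds on $\|\cdot\|_*$ are asserted for every finite $\varrho\geq2$, with implicit constants depending on $\varrho$. We may thus use H\"older's inequality freely. Note that $\E^\circ$ is translation invariant and that $\E^\circ\phi=0$.

For $\phi\in\co_N$ we have
\begin{align}
\Big|\int\phi vv'\Big|&\lesssim\ell^2\big(|\om v||v'|+|v||\om v'|\big),\label{tri}\\
|\om^{-1}(1-P_L)(\phi v)|&\lesssim\ell^2|v|\qquad\text{if }v\in\ct_L.\label{tri2}
\end{align}
Indeed, each block $\Delta_M\phi$ contributes a factor $O(\ell)$. In \eqref{tri}, one of $v,v'$ must have frequency $\gtrsim M$. In \eqref{tri2}, the function $(1-P_L)(\Delta_M\phi\,v)$ has frequencies $\gtrsim M$.

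By \eqref{tri} and the convexity of $W$, we have $D^2H_N[v,v]\geq\frac12|\om v|^2$ when $P_Lv=0$. So, given $P_L\phi$, the pair $(\om(1-P_L)\phi,\ze)$ has a uniformly log-concave law. Such laws satisfy Gaussian concentration for Lipschitz functions and the Poincar\'e inequality, with constants independent of the dimension \cite{BL,BGL}. Applying the latter also to powers of $|F-\E_LF|$, we obtain, for Hilbert-valued $F$,
\begin{equation}\label{poinc}
\E_L|F-\E_LF|^\varrho\lesssim\E_L|\fd F|^\varrho .
\end{equation}

\begin{lemma}\label{lem:poinc}
For every Hilbert-valued polynomial $F$, we have $\|F-\E^\circ F\|_*\lesssim L^C\|\fd F\|_*$. Moreover, on $\co_L$,
\begin{equation}\label{hess0}
|D^2V_{N,L}[v,v']|\lesssim(\ell^4+|m|)\big(|\om v||v'|+|v||\om v'|\big),\qquad|D^nV_{N,L}|\lesssim_nL^{C_n}\quad(n\geq2).
\end{equation}
\end{lemma}

\begin{proof}
Let $v\in\ct_L$. By \eqref{tri2}, $\partial_vV$ is a Lipschitz function of $\om(1-P_L)\phi$ with constant $O(\ell^2|v|)$. Hence
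\begin{equation}\label{score}
\|\partial_vV-\E_L\partial_vV\|_*\lesssim\ell^2|v| .
\end{equation}
By \eqref{diff} and \eqref{poinc}, it follows that $|\partial_v\E_LF|\lesssim\ell^2|\om v|\,\|\fd F\|_*$. Integrating along the segment from $0$ to $P_L\phi$ and using \eqref{poinc} again gives the first claim. The bound on $D^2V_{N,L}$ follows from \eqref{hessform}, \eqref{tri} and \eqref{score}. The higher derivatives are sums of conditional joint cumulants of derivatives of $V$. In these cumulants the first derivatives may be centered and bounded by \eqref{score}, while the other derivatives are $O(L^C)$.
\end{proof}

Next we show that the high blocks do not feel the confinement. Set $\cb_M:=\{\|\Delta_M\phi\|_\infty>RM\ell_M/2\}$.

\begin{lemma}\label{lem:wall}
For every $A$, the conditional probability of $\cb_M$ and each conditional moment of $|D^nW_M|$ are $O(M^{-A})$. This holds under $\E^\circ$ if $M>L$, and uniformly under $\E_L$ if $M\geq L^4$.
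\end{lemma}

\begin{proof}
The variable $\Delta_M\phi(x)$ is $O(M)$-Lipschitz in $\om\phi$. Its conditional mean $a(x,\psi)$ given $P_L\phi=\psi$ satisfies $a(x,0)=0$ and $a(x,\psi)=a(0,\psi(x+\cdot))$. By \eqref{diff} and \eqref{score}, $|\nabla_xa|\lesssim M\ell^2|\om\psi|\lesssim ML^3$. Since $a(\cdot,\psi)$ has frequencies of order $M$, we get $|a|\lesssim L^3$. In both cases, concentration on a grid of $O(M^4)$ points and Bernstein's inequality therefore bound the probability of $\cb_M$ by $CM^4e^{-c'R^2\ell_M^2}$, with $c'>0$.

By \eqref{wall}, it remains to bound the moments of $W_M$ by powers of $M$. By translation invariance $\Delta_M\nabla V_{N,M}(0)=0$. So \eqref{hess0}, at the admissible scale $M$, shows that $H_{N,M}-W_M$ has oscillation $O(M^C)$ in the variable $\Delta_M\phi$. This variable ranges over a convex body of dimension $O(M^4)$, and $W_M$ vanishes on the same body dilated by $\frac12$. Hence $\mathbb P(W_M>t\,|\,P_{M/2}\phi)\le\exp(O(M^C)-t)$.
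\end{proof}

Let $\E_G$ and $\|\cdot\|_G$ be the expectation and the $L^2$ norm for the law under which $(\om\phi,\ze)$ is a standard Gaussian vector in $\ct_N^2$. Wick products and chaos expansions refer to this law. We shall often use
\begin{equation}\label{bubble}
\sup_p\sum_{|q|_\infty\le N}\om_q^{-2}\om_{p-q}^{-2}\lesssim\ell .
\end{equation}

\begin{lemma}\label{lem:transfer}
The moments of $\phi$ under $\E^\circ$ vanish unless the frequencies sum to zero, and
\begin{equation}\label{moments}
\big|\E^\circ|\phi_p|^2-\om_p^{-2}\big|\lesssim L^C\om_p^{-4},\qquad|\E^\circ\phi_p\phi_q\phi_r|\lesssim L^C(\om_p\om_q\om_r)^{-2}.
\end{equation}
For a Hilbert-valued polynomial $F(\phi,\ze)$ we have
\begin{align*}
\|F\|_*&\lesssim L^C\|F\|_G&&\text{if }\deg F\le2,\\
\|F-\E^\circ F\|_*&\lesssim L^C\|F-\E_GF\|_G&&\text{if }\deg F\le3,\\
\|F-\E^\circ F\|_*&\lesssim L^C\big(\|F-\E_GF\|_G+|\E^\circ\fd F|\big)&&\text{if }\deg F\le4.
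\end{align*}
\end{lemma}

\begin{proof}
The first assertion is translation invariance. The bounds \eqref{moments} are trivial if one of the modes belongs to $\ct_L$. Otherwise, Gaussian integration by parts gives
$$\E^\circ\,{:}\phi_{p_1}\cdots\phi_{p_n}{:}\ =\prod_i\om_{p_i}^{-2}\ \E^\circ\big[e^{V+W}\partial_{\phi_{-p_1}}\cdots\partial_{\phi_{-p_n}}e^{-V-W}\big].$$
Lemma \ref{lem:poinc} gives $\|\phi_q\|_*\lesssim L^C/\om_q$. Applying it again, with \eqref{bubble}, gives $\|\ff_p\|_*\lesssim L^C$ for $p\neq0$. The second and third partial derivatives of $V$ obey the same bound, and those of $W$ are covered by Lemma \ref{lem:wall}. This proves \eqref{moments}.

By \eqref{moments} and \eqref{bubble}, the covariance matrices of $(\om\phi,\ze)$ under $\E^\circ$ and $\E_G$ differ by $O(L^C)$ in Hilbert--Schmidt norm. Both means vanish. Thus $|\E^\circ F|\lesssim L^C\|F\|_G$ if $\deg F\le2$. The three estimates now follow by iterating Lemma \ref{lem:poinc}, since $\|\fd F\|_G\lesssim\|F-\E_GF\|_G$ for polynomials of bounded degree.
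\end{proof}

\section{The slow variable: proof of Theorem \ref{main}, part $(i)$}\label{sec:slow}

We return to $V=V_N$. The next proposition is the rigorous form of \eqref{heur}. It provides a variable $X_k/\Gamma_k$ which is close to $\phi_k$ and follows a first-order Langevin equation with friction $\Gamma_k$.

\begin{proposition}\label{prop:slow}
There is an absolute integer $n_0\geq8$ with the following property. Let $L$ be admissible and $L^{n_0}\le\La\le N^{1/2}$. There are a $\ct_L$-valued polynomial $X(\phi,\ze)$ and numbers $\Gamma_k=\Gamma_{-k}\geq1$ such that $X-P_L\ze$ does not depend on $P_L\ze$ and, for $|k|_\infty,|l|_\infty\le L$,
\begin{gather}
\Gamma_k=1+\frac{4\pi^2\la^2\log(N/\La)}{\mu_k}+O(L^{-10}),\label{X0}\\
\|\cl X+P_L\nabla H_{N,\La}\|_*\lesssim L^{-10},\label{X1}\\
\big\|\langle\nabla_\ze X_k,\nabla_\ze X_l\rangle-\Gamma_k\1_{\{k=l\}}\big\|_*\lesssim L^{-10},\label{X2}\\
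\|X_k-\Gamma_k\phi_k\|_*\lesssim\ell^{1/2}.\label{X3}
\end{gather}
The product in \eqref{X2} is Hermitian.
\end{proposition}

Fix $k$. We write $\sum'$ for the sum over pairs $(p,q)$ with $p+q=k$ and $\La<|p|_\infty,|q|_\infty\le N$. We write $F\approx F'$ if
$$\|F-F'-a\|_*\lesssim L^C\La^{-1/8}\quad\text{for some constant }a,$$
with $C$ independent of $n_0$. Two rules will be used throughout. By Lemma \ref{lem:transfer}, a polynomial of degree at most $3$ with Gaussian variance $O(L^C\La^{-1/4})$ is $\approx0$. By Lemma \ref{lem:wall}, $\langle b,\nabla W\rangle\approx0$ if $b$ has frequencies above $\La^{1/2}$ and $\|b\|_*\lesssim L^C$.

\subsection{The effective force}
Let $a(p,q)$ be bounded. Integration by parts in the high mode $p$ gives
$$\E_\La\sump a\,\phi_p\phi_q=\E_\La\sump a\,\om_p^{-2}(\ff-\nabla W)_p\,\phi_q+\text{constant},\qquad\ff_p=\la(\phi^2)_p-m_N\phi_p .$$
The components of $\sum'a\,\om_p^{-2}\ff_p\phi_q$ in the second and third chaoses have variance $O(L^C\La^{-2})$, by \eqref{bubble}. The first chaos comes from contracting $\phi_q$ with a factor of $(\phi^2)_p$. Therefore
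\begin{equation}\label{response}
\E_\La\sump a\,\phi_p\phi_q\approx2\la\Big(\sump\frac a{\om_p^2\om_q^2}\Big)\phi_k .
\end{equation}
There are $O(L\La^3)$ pairs $p+q=k$ with exactly one frequency above $\La$, so
\begin{equation}\label{split}
(\phi^2)_k\approx((P_\La\phi)^2)_k+\sump\phi_p\phi_q .
\end{equation}
Set $\fm_k:=2\la^2\sum'\om_p^{-2}\om_q^{-2}$. From \eqref{diff}, \eqref{response} and \eqref{split} we obtain
\begin{equation}\label{force}
(\nabla H_{N,\La})_k\approx\om_k^2\phi_k+(\nabla W)_k-\la((P_\La\phi)^2)_k+(m_N-\fm_k)\phi_k .
\end{equation}

\subsection{The quadratic corrector}
Write $\cl=\ca_0+\cs+\ca_1-\langle\nabla W,\nabla_\ze\rangle$, where $\ca_0:=\langle\ze,\nabla_\phi\rangle-\langle\om^2\phi,\nabla_\ze\rangle$ and $\ca_1:=\langle\ff,\nabla_\ze\rangle$. For a pair $(p,q)$ put
$$\beta:=\Big(\om_p^2+\om_q^2+\frac{(\om_p^2-\om_q^2)^2}2\Big)^{-1},\quad\alpha:=\beta\Big(1+\frac{\om_p^2+\om_q^2}2\Big),\quad y_{pq}:=\beta\Big(1+\frac{\om_p^2-\om_q^2}2\Big),$$
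and define
$$Q_k:=\sump\big(\alpha\,\phi_p\phi_q+\beta\,\ze_p\ze_q+2y_{pq}\,\ze_p\phi_q\big).$$
The coefficients satisfy
\begin{equation}\label{algebra}
y_{pq}+y_{qp}=2\beta,\qquad\alpha=\beta\om_q^2+y_{pq},\qquad y_{pq}\om_p^2+y_{qp}\om_q^2=1 .
\end{equation}
These relations give the coefficients of $\ze_p\ze_q$, $\ze_p\phi_q$ and $\phi_p\phi_q$ in the identity
\begin{equation}\label{poisson}
(\ca_0+\cs)Q_k=-\sump\phi_p\phi_q+\text{constant}.
\end{equation}
We have $\alpha\lesssim1$, $\beta\lesssim\om_q^{-2}$ and $|y_{pq}|\lesssim\om_q^{-1}$. In particular $z_q:=\partial_{\ze_p}Q_k=2\beta\ze_q+2y_{pq}\phi_q$ satisfies $\|z_q\|_G\lesssim\om_q^{-2}$.

Now $\ca_1Q_k=\sum'z_q\ff_p$, and the mass term in this sum is $\approx0$. By the last relation in \eqref{algebra}, the first chaos of $\la\ca_1Q_k$ is $4\la^2\sum'y_{pq}\om_q^{-2}\phi_k=\fm_k\phi_k$. Also $\cl(\phi_k+\ze_k)=-(\nabla H_N)_k$. Combining this with \eqref{split}, \eqref{force} and \eqref{poisson}, we find
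\begin{equation}\label{afterQ}
\cl(\phi_k+\ze_k+\la Q_k)\approx-(\nabla H_{N,\La})_k+\la^2\cac_k,\qquad\cac_k:=\sump\ \sum_{r+s=p}{:}z_q\phi_r\phi_s{:}\,.
\end{equation}
The term $\cac_k$ is not small, but it oscillates rapidly in time.

\subsection{The cubic corrector}\label{sec:cubic}

\begin{lemma}\label{lem:cubic}
There is an element $\car_k$ of the third chaos, depending only on frequencies above $\La^{1/2}$, such that $\|\car_k\|_G\lesssim\ell\La^{-1/4}$ and $\cl\car_k\approx-\cac_k$.
\end{lemma}

\begin{proof}
For $\si=\pm1$ set $a_p^\si:=\om_p\phi_p+i\si\ze_p$. These variables are orthogonal under $\E_G$, and
$$\ca_0a_p^\si=-i\si\om_pa_p^\si,\qquad\ca_1a_p^\si=i\si\ff_p,\qquad\E_G[a_p^\si\phi_{-p}]=\om_p^{-1}.$$
We can write
$$\cac_k=\sum_{\si_1,\si_2,\si_3}\ \sum_{q+r+s=k}\frac{\gamma_q^{\si_1}}{\om_r\om_s}\,{:}a_q^{\si_1}a_r^{\si_2}a_s^{\si_3}{:}\,,\qquad|\gamma_q^\si|\lesssim\om_q^{-2}\1_{\{|q|_\infty>\La\}}.$$
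Put $\Omega:=\si_1\om_q+\si_2\om_r+\si_3\om_s$.

\smallskip
\noindent\emph{Step 1: Low and resonant terms.} The terms with $\min(|r|_\infty,|s|_\infty)\le\La^{1/2}$ have total variance $\lesssim\La\sum_{|q|>\La}\om_q^{-6}\lesssim\La^{-1}$.

Sort the remaining triples by the dyadic sizes of $q,r,s$, and call the smallest and largest sizes $M_-$ and $M_+$. The two largest sizes are comparable. So there are $O(\ell^2)$ classes, each contains $O(M_-^4M_+^4)$ triples, and on each of them
\begin{equation}\label{box}
\om_q^{-3}\om_r^{-2}\om_s^{-2}\lesssim M_-^{-3}M_+^{-4}.
\end{equation}
Only $O(\La^{1/4}M_-^3M_+^4)$ triples of a class satisfy $|\Omega|\le\La^{1/4}$. To see this, fix the largest frequency. The other two then have a fixed sum $w$, with $|w|\asymp M_+$. The number of choices for them is bounded by the volume of a set
$$\big\{x\in\R^4:\ |x|\lesssim M_-,\ \big||x|\pm|w-x|-t\big|\lesssim\La^{1/4}\big\},\qquad t\in\R.$$
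In the coordinates $\rho_1=|x|$, $\rho_2=|w-x|$, the volume element is $4\pi h\rho_1\rho_2|w|^{-1}d\rho_1d\rho_2$, where $h\le\rho_1$ is the distance to the line $\R w$. The volume is thus $O(M_-^3\La^{1/4})$, as claimed. By \eqref{box}, the resonant terms of a class have variance $\lesssim\La^{1/4}/M_-\lesssim\La^{-1/4}$. Hence all low and resonant terms together are $\approx0$.

\smallskip
\noindent\emph{Step 2: The normal form.} On the set where all three frequencies exceed $\La^{1/2}$ and $|\Omega|>\La^{1/4}$, define
$$b:=\frac{\gamma_q^{\si_1}}{i\,\Omega\,\om_r\om_s},\qquad\car_k:=\sum b\,a_q^{\si_1}a_r^{\si_2}a_s^{\si_3}.$$
No two frequencies of such a triple sum to zero, since the third would then equal $k$. So $\car_k$ lies in the third chaos. By \eqref{box},
$$\|\car_k\|_G^2+\|\cs\car_k\|_G^2\lesssim\sum|b|^2\lesssim\ell^2\La^{-1/2}.$$
By Step 1, $\ca_0\car_k\approx-\cac_k$. The contributions of $\cs$, of the mass and of $W$ are $\approx0$. It remains to show that the quartic polynomial
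$$F:=\sum_p(\phi^2)_p\,\partial_{\ze_p}\car_k$$
is $\approx0$. We use the last estimate of Lemma \ref{lem:transfer}.

\smallskip
\noindent\emph{Step 3: The quartic term.} By \eqref{bubble}, the fourth chaos of $F$ has variance $\lesssim\ell\sum|b|^2$. In the second chaos, a factor of $(\phi^2)_p$ is contracted with one of the two remaining factors $a$. For a given triple, two contractions leave $a_q^{\si_1}$ uncontracted. Their sum is
$$2ib\Big(\frac{\si_2}{\om_s}+\frac{\si_3}{\om_r}\Big)a_q^{\si_1}\phi_{k-q}=2ib\,\frac{\Omega-\si_1\om_q}{\om_r\om_s}\,a_q^{\si_1}\phi_{k-q}.$$
Since $|\Omega-\si_1\om_q|/|\Omega|\lesssim\om_q\La^{-1/4}$, the total coefficient of $a_q^{\si_1}\phi_{k-q}$ from these terms is
$$\lesssim\La^{-1/4}\om_q^{-1}\sum_r\om_r^{-2}\om_s^{-2}\lesssim\ell\La^{-1/4}\om_q^{-1}.$$
In the same way, the contractions that leave $a_s^{\si_3}$ give $a_s^{\si_3}\phi_{k-s}$ a coefficient
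$$\lesssim\La^{-1/4}\sum_q\om_q^{-3}\om_{k-s-q}^{-2}\lesssim\La^{-1/4}\om_s^{-1}.$$
The case of $a_r^{\si_2}$ is symmetric. Summing the squares, we conclude that $\|F-\E_GF\|_G^2\lesssim\ell^3\La^{-1/2}$.

By translation invariance, the only partial derivative of $F$ that can have a nonzero mean under $\E^\circ$ is $\partial_{\phi_k}F=2\sum_p\phi_{p-k}\partial_{\ze_p}\car_k$. Its terms containing $\ze$ have mean zero. So \eqref{moments} and \eqref{box} give
$$|\E^\circ\fd F|\lesssim L^C\sum\frac{|b|}{\om_q\om_r\om_s}\Big(\frac1{\om_q}+\frac1{\om_r}+\frac1{\om_s}\Big)\lesssim L^C\ell^2\La^{-1/4}.$$
Hence $F\approx0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:slow}}
Up to an additive constant, define
$$X_k:=\phi_k+\ze_k+\la Q_k+\la^2\car_k,\qquad\Gamma_k:=1+2\la^2\sump\frac\alpha{\om_p^2\om_q^2}.$$
The construction gives $X_{-k}=\overline{X_k}$. All errors below are $O(L^C\La^{-1/8})$, hence $O(L^{-10})$ once $n_0$ is large enough.

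For \eqref{X0}, note that $2\alpha=(1+(k\cdot p/|p|)^2)^{-1}+O(L^C/|p|)$. Comparing the sum with an integral gives
$$\Gamma_k=1+\la^2\log\frac N\La\int_{S^3}\frac{dv}{1+(k\cdot v)^2}+O(L^C/\La),$$
and the integral equals $4\pi\int_{-1}^1\frac{\sqrt{1-t^2}}{1+|k|^2t^2}\,dt=4\pi^2/\mu_k$.

By \eqref{afterQ} and Lemma \ref{lem:cubic}, $\cl X_k\approx-(\nabla H_{N,\La})_k$. Both sides have mean zero, so the constant hidden in $\approx$ is as small as the error. This is \eqref{X1}.

The quadratic polynomial $\langle\nabla_\ze Q_k,\nabla_\ze Q_l\rangle$ has Gaussian variance $\lesssim\sum_{|q|>\La}\om_q^{-8}\lesssim\La^{-4}$. Its Gaussian mean is zero if $k\ne l$. If $k=l$, pairing \eqref{poisson} with $\overline{Q_k}$ shows that the mean is $2\sum'\alpha\,\om_p^{-2}\om_q^{-2}$. Lemmas \ref{lem:transfer} and \ref{lem:cubic} now give \eqref{X2}.

Similarly, $|\fd Q_k|^2$ has Gaussian mean $O(\ell)$ and variance $O(\La^{-4})$, so $\|\fd Q_k\|_*\lesssim\ell^{1/2}$. By \eqref{poinc} at the scale $\La$, we get $\|Q_k-\E_\La Q_k\|_*\lesssim\ell^{1/2}$. Finally $\la\E_\La Q_k\approx(\Gamma_k-1)\phi_k$ by \eqref{response}, and $\car_k\approx0$. A suitable choice of the additive constant gives \eqref{X3}.\qed

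\subsection{Tightness}
Let $\eta<1/(2n_0)$. Take for $L$ the smallest admissible scale, and $\La:=L^{n_0}\le N^{1/2}$. By \eqref{X0}, $\tau_N/\Gamma_k\le2\mu_k$. We claim that for $|k|_\infty\le\ell$ and $0<\delta\le1$,
\begin{equation}\label{modulus}
\Big\|\sup_{s,t\le T,\ |t-s|\le\delta}\big|(u_N)_k(\tau_Nt)-(u_N)_k(\tau_Ns)\big|\Big\|_{L^4(\mathbb P)}\le\om_k\big(C_T\delta^{1/4}+O_T(\ell^{-1/16})\big),
\end{equation}
where $C_T$ depends only on $T$.

Set $\tilde X(\phi,\ze):=X(\phi,-\ze)$. Apply It\^o's formula to $X_k$ along the solution and along its time reversal, and subtract. The drift $\nabla H_{N,\La}$ does not depend on $\ze$, so it cancels. Thus the increments of $(X_k+\tilde X_k)/(2\Gamma_k)$ are those of a forward martingale, a backward martingale, and an integral of the error in \eqref{X1}. The total variation of this integral on $[0,T\tau_N]$ is $O_T(\om_kL^{-10})$ in $L^4$. By \eqref{X2} and the Burkholder--Davis--Gundy inequality, the oscillation of either martingale on an interval of length $\delta\tau_N$ has fourth moment at most an absolute constant times $(\delta\tau_N/\Gamma_k)^2$. Summing over $O(T/\delta+1)$ intervals gives the first term in \eqref{modulus}.

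To return to $\phi_k$, take about $\ell^{7/4}$ equally spaced times in $[0,T\tau_N]$. By \eqref{X3}, the maximum of $|(X_k+\tilde X_k)/(2\Gamma_k)-\phi_k|$ over these times is $O(\om_k\ell^{7/16-1/2})$ in $L^4$. Since $\partial_t\phi_k=\ze_k$ is a standard Gaussian variable, the largest oscillation of $\phi_k$ between consecutive times is $O_T(\ell^{7/16-3/4})$ in $L^4$. This proves \eqref{modulus}.

All the sets $\co_N$ lie in one compact subset of $H^{-1-\varepsilon}$. Hence \eqref{modulus} implies tightness, and part $(i)$ follows.\qed

\section{Convergence of the Gibbs measures}\label{sec:measure}

From now on $m_N:=2\la^2\sum_{|p|_\infty\le N}\om_p^{-4}$. The estimates in this section are again uniform for $\la$ in a bounded set.

\begin{lemma}\label{lem:consist}
There are constants $c_N$ and $\eta'>0$ such that
$$\sup_{\co_L}|V_{N,L}-V_{N/2,L}|\lesssim N^{-1/20}\qquad\text{for all }L\le N^{\eta'}.$$
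For fixed $N$, $c_N\to0$ as $\la\to0$.
\end{lemma}

\begin{proof}
A bound on the oscillation of the difference of two potentials persists when further modes are integrated out. So we may take $L=N^{\eta'}$, which is admissible. Let $V$ be given by \eqref{general}, with
$$m=m_{N/2}+\theta^2(m_N-m_{N/2}),\qquad c=0,$$
and let $\Theta:=\partial_\theta V$. At $\theta=0$ the top block decouples. The linear counterterm does not affect laws conditioned on $P_L\phi$. Hence, up to a constant,
$$V_{N,L}-V_{N/2,L}=(c_N-c_{N/2})\phi_0+\int_0^1\E_L\Theta\,d\theta,$$
where $\E_L$ depends on $\theta$. It suffices to show that
\begin{equation}\label{affine}
\E_L\Theta\ \text{ is an affine function of }\phi_0,\text{ up to a uniform error }O(L^CN^{-1/10}).
\end{equation}
Indeed, we then take $\eta'$ small, set $c_N=0$ for small $N$, and choose $c_N-c_{N/2}$ to cancel the integrated slope. For fixed $N$, the slopes produced below are $O(\la)$, because $\Theta$ is.

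\smallskip
\noindent\emph{Step 1: Two integrations by parts.} Let $M:=N^{9/10}$ and $\psi:=P_M\phi$. Let $\chi$ be an independent Gaussian field with covariance $\om^{-2}(P_N-P_M)$. For a polynomial $F(\phi)$ put $\Pi F:=\E_\chi F(\psi+\chi)$ and
$$B_F:=\om^{-2}(1-P_M)\int_0^\infty e^{-t}\,\E_\chi\nabla F\big(\psi+e^{-t}(\phi-\psi)+\sqrt{1-e^{-2t}}\,\chi\big)\,dt,\qquad\ck F:=\langle B_F,\nabla V\rangle .$$
Mehler's formula gives $F-\Pi F=\langle\om^2\phi,B_F\rangle-\dv B_F$. Integrating by parts, we get $\E_LF=\E_L[\Pi F-\ck F-\langle B_F,\nabla W\rangle]$. We apply this to $\Theta$ and to $\ck\Theta$. In both cases $|B_F|\lesssim N^C$ on $\co_N$, so Lemma \ref{lem:wall} yields
\begin{equation}\label{twice}
\E_L\Theta=\E_L\big[\Pi\Theta-\Pi\ck\Theta+\ck^2\Theta\big]+O(N^{-1}).
\end{equation}

\smallskip
\noindent\emph{Step 2: The explicit terms.} We compute modulo affine functions of $\phi_0$. First, $\Pi\Theta=\theta(m_N-m_{N/2})|\psi|^2$. Next, $\Pi\ck\Theta$ is the covariance in $\chi$ of $\Theta(\psi+\chi)$ and $V(\psi+\chi)$. The first chaos of $\Theta(\psi+\chi)$ vanishes, since $\psi^2$ has frequencies at most $2M\le N/2$. The third chaos contributes a constant, and the mass terms contribute affine functions of $\phi_0$. What remains is
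$$\Pi\ck\Theta=2\theta\la^2\sum_k|\psi_k|^2\big(I_N(k)-I_{N/2}(k)\big),\qquad I_n(k):=\sum_{\substack{p+q=k\\M<|p|_\infty,|q|_\infty\le n}}\om_p^{-2}\om_q^{-2}.$$
We have $2\la^2(I_N(k)-I_{N/2}(k))=m_N-m_{N/2}+O(|k|/N)$. Thus
$$\Pi\Theta-\Pi\ck\Theta=\sum_{|k|_\infty\le M}O(|k|/N)\,|\phi_k|^2 .$$
This polynomial has Gaussian variance $O(M^2/N^2)$. By Lemma \ref{lem:transfer}, its contribution satisfies \eqref{affine}.

\smallskip
\noindent\emph{Step 3: The remainder.} Say that $F$ has \emph{size} $S$ if, for all $\phi\in\ct_N$, all $j\geq1$ and all exponents with $\sum_i1/r_i=1$,
$$|D^jF(\phi)[v_1,\dots,v_j]|\lesssim\ell^CSN^{-j}\big(1+\|\phi\|_\infty/N\big)^C\prod_i\|v_i\|_{L^{r_i}(\T^4)}.$$
On every $L^r(\T^4)$, the projections $P_M,P_{N/2},P_N$ have norm $O(\ell^4)$, and $\om^{-2}(P_N-P_M)$ has norm $O(\ell^4M^{-2})$. In particular $V$ and $\Theta$ have size $N^3$.

If $F$ has size $S$, then $\ck F$ has size $SNM^{-2}$. Indeed, by Leibniz's rule, $D^j\ck F$ is a sum of averages of pairings of $D^i\nabla F$ with $D^{j-i}\nabla V$ through $\om^{-2}(P_N-P_M)$. By duality, the two factors are bounded in conjugate Lebesgue spaces, with constants $SN^{-i-1}$ and $N^{2-j+i}$. The average over $\chi$ costs a power of $\ell$, since $\|\chi\|_\infty/(N\ell)$ has bounded moments.

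Hence $F:=\ck^2\Theta$ has size $N^{7/5}$. On $\co_N$ this gives
$$|\nabla F|\lesssim\ell^CN^{2/5},\qquad|D^2F[v,v']|\lesssim\ell^CN^{-3/5}|v||v'| .$$
Since $F$ is translation invariant, $F':=F-\E^\circ[\partial_{\phi_0}F]\phi_0$ satisfies $\E^\circ\nabla F'=0$. By Lemma \ref{lem:poinc}, $\|(\nabla F')_p\|_*\lesssim L^CN^{-3/5}$ for each $p$. We use this for $|p|\le N^{1/2}$, and the bound on $|\nabla F|$ for the other modes. This gives
$$\|\fd F'\|_*\lesssim L^C\big(N^{1/2}N^{-3/5}+N^{-1/2}N^{2/5}\big)\lesssim L^CN^{-1/10}.$$
A last application of Lemma \ref{lem:poinc} completes the proof of \eqref{affine}.
\end{proof}

We fix these constants $c_N$ for the rest of the paper.

\begin{proposition}\label{prop:measure}
For each $L$, $V_{N,L}$ converges in $C^\infty(\overline{\co_L})$ to a function $V_{\infty,L}$. There is an integer $n_1\geq2$ such that
\begin{equation}\label{close}
\|V_{N,L}-V_{L^{n_1},L}\|_{C^2(\overline{\co_L})}\lesssim L^{-1}\qquad\text{for }L^{n_1}\le N\le\infty .
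\end{equation}
For all $L\le N\le\infty$, we have on $\co_L$
\begin{equation}\label{hess}
|D^2V_{N,L}[v,v']|\lesssim\ell_L^4\big(|\om v||v'|+|v||\om v'|\big).
\end{equation}
\end{proposition}

\begin{proof}
For $n\geq2$ and every $L\le N$, we have $|D^nV_{N,L}|\lesssim(L\ell)^{C_n}$. For admissible $L$ this is \eqref{hess0}. For smaller $L$, start from the smallest admissible scale and integrate out further. The resulting cumulants are bounded by oscillations of first derivatives and suprema of higher ones.

The convex set $\co_L$ contains a ball of radius $\gtrsim L^{-C}$ and has diameter $\lesssim L^C$. So Taylor's formula interpolates between these bounds and Lemma \ref{lem:consist}. It gives, for $L\le N^{\eta'}$ and some $\eta_n>0$,
$$\|V_{N,L}-V_{N/2,L}\|_{C^n}\lesssim_n(L\ell)^{C_n}N^{-\eta_n}.$$
Summing over dyadic $N$ proves the convergence and \eqref{close}. If $L$ is large and $L\le N\le L^{n_1}$, then $L$ is admissible and $\ell\lesssim\ell_L$, so \eqref{hess} follows from \eqref{hess0}. It extends to larger $N$ by \eqref{close}. For bounded $L$ it follows from the convergence.
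\end{proof}

The limiting marginals are consistent. They define a measure $\nu=\nu_\infty$, and $\nu_N\to\nu$ weakly because all these measures live on one compact set.

We can also identify the force under $\nu$. Fix $k$ and apply \eqref{force} with $N=\La^{n_1}$ and the smallest admissible $L$, which is of order $\ell_\La^5$. Since $m_N-\fm_k=m_\La+O_k(\La^{-1})$, we deduce from \eqref{close} that there are constants $\tilde c_\La$ such that, as $\La\to\infty$,
\begin{equation}\label{drift}
\big(\nabla H_{\infty,\La}-\om^2\phi-\nabla W+\la(P_\La\phi)^2-m_\La\phi-\tilde c_\La\big)_k\longrightarrow0\quad\text{in }L^2(\nu).
\end{equation}
No constant is needed for $k\ne0$, by translation invariance.

\section{The parabolic limit: proof of Theorem \ref{main}, part $(ii)$}\label{sec:limit}

Let $L_*\asymp\ell^5$ be the smallest admissible scale, and set $\La_*:=L_*^{n_0}$. Proposition \ref{prop:slow} accounts for the modes above $\La_*$. The force due to the modes between a fixed scale and $\La_*$ is not small in $L^2$. We must show that it averages out in time.

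\subsection{Increments of the effective force}
In this subsection $N=\infty$ is allowed. A \emph{field of level $L$} is a map $b\in C_c^\infty(\co_L;\ct_L)$, evaluated at $P_L\phi$. For $M\geq L$ put
$$\delta_M(b):=\langle b,\nabla H_{N,M}\rangle-\dv b,$$
so that $\E[F\delta_M(b)]=\E\langle\nabla F,b\rangle$ for smooth functions $F$ of $P_M\phi$. With $Z^M:=P_{M/2}\nabla V_{N,M}-\nabla V_{N,M/2}$, we have $\E_{M/2}Z^M=0$ and
\begin{equation}\label{tele}
\delta_\La(b)-\delta_L(b)=\sum_{L<M\le\La}\langle b,Z^M\rangle .
\end{equation}
By \eqref{hess}, for $M$ larger than some $M_0$, the Hessian of $H_{N,M}$ on the top block is $\gtrsim M^2$. So for functions of $P_M\phi$,
\begin{equation}\label{top}
\Var_{M/2}(F)\lesssim M^{-2}\,\E_{M/2}|\nabla F|^2 .
\end{equation}
Together with \eqref{hess}, this gives $\E_{M/2}\langle v,Z^M\rangle^2\lesssim\ell_M^8|v|^2$. For $M\le M_0$ the same bound follows from Proposition \ref{prop:measure}.

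Let $\cf_M$ be the space of $F\in C^\infty(\overline{\co_M})$ with $\E_{M/2}F=0$, normed by $\|F\|_\cf:=\|F\|+\|\om^{-1}\nabla F\|$. If $b$ has level less than $M$, then $\langle b,Z^M\rangle\in\cf_M$. The last bound and \eqref{hess} give
\begin{equation}\label{Z}
\|\langle b,Z^M\rangle\|\lesssim\ell_M^4\|b\|,\qquad\|\langle b,Z^M\rangle\|_\cf\lesssim\ell_M^4\big(\|\om b\|+\|Db\|\big).
\end{equation}
Finally, for $h\in C_c^\infty(\co_M)$ and positive multipliers $a,a'$, integration by parts gives Bochner's identity
\begin{equation}\label{bochner}
\E\big[\delta_M(a\nabla h)\,\delta_M(a'\nabla h)\big]=\|a^{1/2}D^2h\,a'^{1/2}\|^2+\E\,D^2H_{N,M}[a\nabla h,a'\nabla h].
\end{equation}

\begin{lemma}\label{lem:div}
If $M>M_0$ and $F\in\cf_M$, there is a field $b$ of level $M$ such that
$$\|F-\delta_M(b)\|+\|b\|\lesssim M^{-1}\|F\|,\qquad\|\om^{-1/2}Db\|\lesssim M^{-1/2}\ell_M^2\|F\|_\cf .$$
\end{lemma}

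\begin{proof}
Let $h$ solve $h+\delta_M(\nabla h)=F$, and let $h_n\in C_c^\infty(\co_M)$ be the approximations given by Lemma \ref{lem:core}. By \eqref{top},
$$\|h\|^2+\|\nabla h\|^2=\E[F(h-\E_{M/2}h)]\lesssim M^{-1}\|F\|\|\nabla h\| .$$
This gives the first estimate for $b=\nabla h_n$ and $n$ large.

For the second, use the multiplier $a:=\sum_KK^{-1}\Delta_K\asymp\om^{-1}$. The Hessian of $H_{N,M}-V_{N,M}$ is nonnegative and block diagonal, and $a\le1$ is scalar on each block. Comparing \eqref{bochner} for the pairs $(a,a)$ and $(1,1)$ therefore shows that $\delta_M(a\nabla h_n)$ is bounded in $L^2$ as $n\to\infty$. Consequently
$$\E\big[\delta_M(a\nabla h_n)\delta_M(\nabla h_n)\big]=\E\langle a\nabla h_n,\nabla(F-h)\rangle+o(1)\le\|\nabla h\|\|a\nabla F\|+o(1).$$
Now \eqref{bochner} for the pair $(a,1)$, together with \eqref{hess}, gives
$$\|a^{1/2}D^2h_n\|^2\lesssim\|\nabla h\|\|a\nabla F\|+M\ell_M^4\|\nabla h\|^2+o(1).$$
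The second estimate follows.
\end{proof}

\subsection{Averaging of the intermediate scales}
Fix $\ka>0$, and let $\mathsf G_N:=(\ka-\tau_N\cl)^{-1}$ be the resolvent of the accelerated process. Let $g_0(\phi,\ze)$ be smooth with $|g_0|\le1$, and set $g:=\mathsf G_N^*g_0$. By Lemma \ref{lem:res},
\begin{equation}\label{g}
|g|\lesssim1,\qquad\|\nabla_\ze g\|\lesssim\tau_N^{-1/2},\qquad\E[g\,(\ka-\tau_N\cl)\Psi]=\E[g_0\Psi]
\end{equation}
for all the test functions $\Psi$ used below. All estimates will be uniform in $g_0$.

\begin{lemma}\label{lem:energy}
Let $L,\La$ be as in Proposition \ref{prop:slow}, and let $b$ have level at most $L$. With the multiplier $\rho:=\om^{-1/2}+\ell^{-1/2}$, we have
$$\big|\E[g\,\delta_\La(b)]\big|\lesssim\|\rho b\|+\|\rho Db\| .$$
\end{lemma}

\begin{proof}
Split $X=X^e+X^o$ into its even and odd parts in $\ze$. The operator $\ca$ reverses parity and $\cs$ preserves it. So \eqref{X1} gives
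$$\ca X^o+\cs X^e=-P_L\nabla H_{N,\La}+\mathsf e,\qquad\|\mathsf e\|_*\lesssim L^{-10}.$$
Choose real orthonormal coordinates on $\ct_L$, and set $\Upsilon_j:=\langle\partial_jb,X^o\rangle$. Since $X-P_L\ze$ does not depend on $P_L\ze$, we have $\dv b=\sum_j\partial_{\ze_j}\Upsilon_j$. Therefore
\begin{equation}\label{keyid}
\delta_\La(b)=-\cl\langle b,X^o\rangle+\cs\langle b,X^o-X^e\rangle+\langle b,\mathsf e\rangle+\sum_j(\ze_j-\partial_{\ze_j})\Upsilon_j .
\end{equation}
If $v\in\ct_L$ is a function of $P_L\phi$, then \eqref{X2} and \eqref{X0} give
$$\|\nabla_\ze\langle v,X\rangle\|^2\lesssim\E\sum_k\Gamma_k|v_k|^2\lesssim\tau_N\|\rho v\|^2 .$$
By symmetry in $\ze$, the same holds for $X^e$ and $X^o$. By the Gaussian Poincar\'e inequality in $\ze$, it also holds for $\|\langle v,X^o\rangle\|^2$.

Now pair \eqref{keyid} with $g$ and use \eqref{g}. The first term gives $O(\tau_N^{-1/2}\|\rho b\|)$. After an integration by parts in $\ze$, the second gives $O(\|\rho b\|)$ and the fourth gives $O(\|\rho Db\|)$. The third gives $O(L^{-10}\|b\|)$, and $L\geq\ell$.
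\end{proof}

\begin{proposition}\label{prop:average}
Set $\epsilon_0:=1/(20n_0)$. Uniformly in $N$, for all $2\le M\le\La_*$ and $F\in\cf_M$,
$$|\E[gF]|\lesssim M^{-\epsilon_0}\|F\|_\cf .$$
\end{proposition}

\begin{proof}
For a given $N$, let $S$ be the best constant in this inequality. It is finite because $g$ is bounded. Let $M>M_0$, and take $b$ from Lemma \ref{lem:div}. Put $L:=\max(M,L_*)$ and $\La:=L^{n_0}$, which is at most a power of $\ell$. By \eqref{tele},
$$F=\big(F-\delta_M(b)\big)+\delta_\La(b)-\sum_{M<K\le\La}\langle b,Z^K\rangle .$$
Since $M\le\La_*$, we have $\ell^{-1/2}\lesssim M^{-2\epsilon_0}$. Hence $\rho\lesssim M^{1/2-2\epsilon_0}\om^{-1/2}$ on $\ct_M$, and Lemma \ref{lem:energy} gives
$$|\E[g\,\delta_\La(b)]|\lesssim M^{-2\epsilon_0}\ell_M^2\|F\|_\cf .$$
By \eqref{Z}, the term $F-\delta_M(b)$ and the terms with $K\le M^{n_0}$ have total $L^2$ norm $O(M^{-1}\ell_M^5\|F\|)$. Terms with $K>M^{n_0}$ occur only if $\La=\La_*$, so they can be bounded using $S$. As $\|\om b\|+\|Db\|\lesssim\ell_M^2\|F\|_\cf$, they contribute $O(SM^{-1/20}\ell_M^6\|F\|_\cf)$. Altogether,
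$$M^{\epsilon_0}|\E[gF]|\lesssim\big(1+SM^{\epsilon_0-1/20}\ell_M^6\big)\|F\|_\cf .$$
For $M$ above a constant independent of $N$, the total coefficient of $S$ is at most $\frac12$. For smaller $M$ we use $|g|\lesssim1$. Thus $S\le O(1)+S/2$.
\end{proof}

\subsection{The limiting diffusion}\label{sec:form}
In this subsection $N=\infty$. Let $F$ be a smooth function of finitely many modes, and let $F_M:=\E_MF$. Let $L>M_0$, and let $b$ be either a field of level at most $L$ or a constant vector in $\ct_L$. By \eqref{tele}, \eqref{top} and \eqref{Z},
$$\big|\E\langle\nabla F,b\rangle-\E[F\delta_L(b)]\big|\lesssim\sum_{M>L}M^{-1}\ell_M^4\|\nabla F_M\|\|b\| .$$
Here $\E[F\delta_L(b)]=\E\langle\nabla F_L,b\rangle$. Taking the supremum over $b$ gives
$$\|\nabla F_L\|\le\|\nabla F\|+O(L^{-1/2})\sup_{M>L}\|\nabla F_M\| .$$
The supremum is finite, since $F_M=F$ for large $M$. So $\|\nabla F_L\|\le2\|\nabla F\|$ for all $L$ above a constant independent of $F$. For such $L$,
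\begin{equation}\label{ibp}
\big|\E\langle\nabla F,b\rangle-\E[F\delta_L(b)]\big|\lesssim L^{-1/2}\|\nabla F\|\|b\| .
\end{equation}
Suppose that $F^{(n)}\to0$ and $\mu^{1/2}\nabla F^{(n)}\to\Xi$ in $L^2(\nu)$. Letting $n\to\infty$ and then $L\to\infty$ in \eqref{ibp} shows that $\E\langle\mu^{-1/2}\Xi,b\rangle=0$ for every field $b$. Hence $\Xi=0$, and $\ce$ is closable.

Its closure is a regular, strongly local Dirichlet form on the compact support of $\nu$. Let $\cg$ be its generator and $u$ its stationary diffusion. For $F$ in the form domain, the martingale part of $F(u)$ has bracket $2\int_0^t\langle\nabla F,\mu\nabla F\rangle(u(s))\,ds$; see \cite[Chapters 5 and 7]{FOT}.

To obtain \eqref{limit}, fix a real trigonometric polynomial $v$. Put $F(\phi):=\langle\phi,v\rangle$ and
$$F^L:=(1-\cg)^{-1}\big(F+\delta_L(\mu v)\big).$$
By \eqref{ibp} with $b=\mu v$, we have $F^L\to F$ in the form norm. Also $\cg F^L=F^L-F-\langle\mu v,\nabla H_{\infty,L}\rangle$. Passing to the limit in Dynkin's formula for $F^L$ shows that
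$$\langle u(t)-u(0),v\rangle+\int_0^t\langle\mu v,\nabla H_{\infty,L}(P_Lu(s))\rangle\,ds$$
converges in $L^2(\mathbb P)$ to a continuous martingale with bracket $2t\langle v,\mu v\rangle$. This martingale is linear in $v$. L\'evy's characterization and \eqref{drift} now give \eqref{limit}.

\subsection{Conclusion}
Let $f$ be a smooth function of $P_J\phi$. For $L\geq J$, let $h_L$ solve $\ka h_L+\delta_L(\mu\nabla h_L)=f$ under $\nu$, as in Lemma \ref{lem:core}. Then $h_L$ is the orthogonal projection of $(\ka-\cg)^{-1}f$, for the form $\ka\|\cdot\|^2+\ce$, onto the closure of the smooth functions of $P_L\phi$. So $h_L\to(\ka-\cg)^{-1}f$ in $L^2(\nu)$. Choose $h\in C_c^\infty(\co_L)$ within $1/L$ of $h_L$ in graph norm. We shall prove that
\begin{equation}\label{resolvent}
\limsup_{N\to\infty}\E\big|\mathsf G_Nf-h\big|\lesssim L^{-\epsilon_0/3}.
\end{equation}

\smallskip
\noindent\emph{Step 1: Regularity of $h$.} Put $b:=\mu\nabla h$. Under $\nu$, both $\|\delta_L(b)\|$ and $\|\om^{-1/2}b\|$ are bounded uniformly in $L$. By interpolation, $\|b\|\lesssim\|\om b\|^{1/3}$. From \eqref{bochner} with $a=a'=\mu$ and \eqref{hess}, we get
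$$\|\mu^{1/2}D^2h\,\mu^{1/2}\|^2+\|\om b\|^2\lesssim1+\ell_L^4\|\om b\|^{4/3}.$$
Hence, for all $K\le L$,
\begin{equation}\label{regh}
\|\om b\|\lesssim\ell_L^6,\qquad\|DP_Kb\|\lesssim K^{1/2}\ell_L^6 .
\end{equation}
By Proposition \ref{prop:measure}, the same bounds hold under $\nu_N$ for large $N$.

\smallskip
\noindent\emph{Step 2: The perturbed test function.} Keep $L$ and $h$ fixed and let $N\to\infty$. Take $X$ from Proposition \ref{prop:slow} at the scales $(L_*,\La_*)$. Define $Y\in\ct_L$ by $Y_k:=X_k/\Gamma_k$. By \eqref{X0} and \eqref{X3},
$$\tau_N/\Gamma_k=\mu_k+O_L(\ell^{-1}\log\ell),\qquad\|Y-P_L\phi\|\lesssim_L\ell^{-1/2}.$$
By \eqref{Z}, $\|P_L\nabla H_{N,\La_*}\|\lesssim_L(\log\ell)^5$. We insert these bounds, together with \eqref{X1} and \eqref{X2}, in the chain rule
$$\cl[h(Y)]=\langle\nabla h(Y),\cl Y\rangle+\sum_jD^2h(Y)[\partial_{\ze_j}Y,\partial_{\ze_j}Y].$$
This gives $\tau_N\cl[h(Y)]=-\delta_{\La_*}(b)+o(1)$ and $h(Y)=h+o(1)$ in $L^1$. By \eqref{tele} and Proposition \ref{prop:measure}, it follows that
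\begin{equation}\label{ptf}
(\ka-\tau_N\cl)[h(Y)]=f+\sum_{L<M\le\La_*}\langle b,Z^M\rangle+O(L^{-1})+o(1)\qquad\text{in }L^1.
\end{equation}

\smallskip
\noindent\emph{Step 3: The intermediate scales.} We pair the sum in \eqref{ptf} with $g$, and split $b=P_Kb+(1-P_K)b$ with $K:=L^{\epsilon_0}$. We use \eqref{Z} and \eqref{regh} in three ways.
\begin{itemize}
\item For $P_Kb$, Proposition \ref{prop:average} gives $O(L^{-\epsilon_0}K^{1/2}\ell_L^{10})$.
\item For $(1-P_K)b$ and $M\le L^{1/\epsilon_0}$, the $L^2$ bound gives $O(K^{-1}\ell_L^{11})$.
\item For $(1-P_K)b$ and $M>L^{1/\epsilon_0}$, Proposition \ref{prop:average} gives $O(L^{-1/2}\ell_L^{10})$.
\end{itemize}
Each bound is $O(L^{-\epsilon_0/3})$. By \eqref{g} and \eqref{ptf},
$$\E[g_0h]=\E[gf]+O(L^{-\epsilon_0/3})+o(1)=\E[g_0\,\mathsf G_Nf]+O(L^{-\epsilon_0/3})+o(1).$$
Taking the supremum over $g_0$ proves \eqref{resolvent}.

\smallskip
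\noindent\emph{Step 4: Identification.} By part $(i)$, the processes $u_N(\tau_N\,\cdot)$ are tight. Any limit point $\bar u$ is stationary with marginal $\nu$. Let $\Psi$ be a bounded continuous functional of the path up to time $s$. We apply the Markov property of \eqref{eq} at time $\tau_Ns$, use \eqref{resolvent}, and let first $N$ and then $L$ tend to infinity. This gives
$$\E\Big[\Psi(\bar u)\int_0^\infty e^{-\ka t}f(\bar u(s+t))\,dt\Big]=\E\big[\Psi(\bar u)\,(\ka-\cg)^{-1}f(\bar u(s))\big]\qquad\text{for all }\ka>0 .$$
By uniqueness of Laplace transforms and continuity in $t$, the process $\bar u$ is Markov with semigroup $e^{t\cg}$. So it has the law of $u$. This proves part $(ii)$.\qed

\section{The confinement: proof of Theorem \ref{main}, part $(iii)$}\label{sec:wall}

Let $0<|\la|\le1$, and put
$$o_M:=\sup\big\{\|\Delta_M(u_N(\tau_Nt)-u_N(\tau_Ns))\|_\infty:\ s,t\le T,\ |t-s|\le M^{-300}\big\}.$$
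For large $N$ we have $\E\,o_M\le C_T$ for all $M$, with $C_T$ depending only on $T$. If $M\le\ell^{1/200}$, this follows by summing \eqref{modulus} over $O(M^4)$ modes. If $M>\ell^{1/200}$, then $\tau_N\lesssim M^{200}$. In that case we use $\partial_t\phi_k=\ze_k$ and H\"older's inequality in time, which give $\E\,o_M\le C_TM^4\tau_NM^{-225}$.

By stationarity, a union bound over a time grid of mesh $M^{-300}$, and Markov's inequality,
$$\mathbb P\big(\exists\,t\le T\tau_N:\ W(u_N(t))>0\big)\le C_T\sum_M\Big(M^{300}\nu_N(\cb_M)+\frac1{RM}\Big).$$
For fixed $R$, we have $\nu_N(\cb_M)\lesssim M^{-301}$ uniformly in $N$ and $\la$. Indeed, by \eqref{close} we may assume $N\le M^{n_1}$. Then, for large $M$, Lemma \ref{lem:wall} applies with $L\asymp\ell_M^5$.

The convergence in Proposition \ref{prop:measure} is uniform in $\la$, and $V_{N,M}\to0$ as $\la\to0$ for fixed $N$. Hence $V_{\infty,M}\to0$ as $\la\to0$. So $\nu(\cb_M)$ converges to the probability of $\cb_M$ under the Gaussian law reweighted by $e^{-W_M}$. This weight is at most $1$, and equals $1$ outside $\cb_M$. The limit is therefore at most the Gaussian probability, which is $O(M^4e^{-c'R^2\ell_M^2})$ with absolute constants. By dominated convergence,
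$$\limsup_{\la\to0}\ \limsup_{N\to\infty}\ \mathbb P\big(\exists\,t\le T\tau_N:\ W(u_N(t))>0\big)\le C_T\Big(\sum_MM^{304}e^{-c'R^2\ell_M^2}+\frac1R\Big).$$
The right-hand side tends to $0$ as $R\to\infty$, and $\nabla W=0$ wherever $W=0$.\qed

\appendix
\section{Two facts about resolvents}

The first lemma concerns a fixed finite-dimensional marginal, so no uniformity is required.

\begin{lemma}\label{lem:core}
Let $a$ be a positive multiplier, $\ka>0$ and $F\in C^\infty(\overline{\co_M})$. Consider the Friedrichs extension of the operator $h\mapsto\delta_M(a\nabla h)$ on $C_c^\infty(\co_M)$. Its form domain contains $C^\infty(\overline{\co_M})$. The solution of $\ka h+\delta_M(a\nabla h)=F$ is a limit, in graph norm, of functions in $C_c^\infty(\co_M)$.
\end{lemma}

\begin{proof}
Let $\chi_n:=\chi(W-n)$, where $\chi$ is smooth, equal to $1$ on $\R_-$ and to $0$ on $[1,\infty)$. The set $\{W\geq n-1\}$ has probability $O(e^{-n})$. By \eqref{wall}, the derivatives of $W$ are bounded by powers of $n$ on $\{W\le n+2\}$. So $\nabla\chi_n$ and $\delta_M(a\nabla\chi_n)$ tend to zero in $L^2$. This proves the first claim.

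The resolvent is Markovian, so $h$ is bounded. It is smooth by elliptic regularity. Test its equation against $h$ times the square of a cutoff to $\{n-1\le W\le n+2\}$. This gives $\E[|\nabla h|^2\1_{\{n\le W\le n+1\}}]\lesssim n^Ce^{-n}$. By Leibniz's rule, $\chi_nh\to h$ in graph norm.
\end{proof}

\begin{lemma}\label{lem:res}
Let $g_0$ be smooth with $|g_0|\le1$, and let $g=\mathsf G_N^*g_0$. Then $|g|\le1/\ka$ and $\tau_N\|\nabla_\ze g\|^2\le1/\ka$. Moreover, $\E[g(\ka-\tau_N\cl)\Psi]=\E[g_0\Psi]$ for every smooth $\Psi$ such that $\Psi$, $\nabla_\ze\Psi$ and $\cl\Psi$ belong to $L^2$.
\end{lemma}

\begin{proof}
The operator $\mathsf G_N^*$ is the resolvent of the time-reversed process, so $|g|\le1/\ka$. It\^o's formula along the stationary solution gives $\Psi=\mathsf G_N(\ka-\tau_N\cl)\Psi$, which implies the identity. In particular $(\ka+\tau_N\ca-\tau_N\cs)g=g_0$ in the sense of distributions, and $g$ is smooth by H\"ormander's theorem.

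With $\chi$ as above, set $\chi_n:=\chi(H_N+\frac12|\ze|^2-n)$. This function has compact support, and satisfies $\ca\chi_n=0$ and $\|\nabla_\ze\chi_n\|\to0$. Testing the equation against $g\chi_n^2$ gives
$$\ka\|g\chi_n\|^2+\tau_N\|\nabla_\ze(g\chi_n)\|^2=\E[g_0g\chi_n^2]+\tau_N\|g\nabla_\ze\chi_n\|^2 .$$
It remains to let $n\to\infty$.
\end{proof}

\end{document}
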